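\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\setenumerate{label=\textup{(}\roman*\textup{)}}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\car}{\operatorname{car}}
\newcommand{\li}{\operatorname{li}}

\title[An inverse theorem for products of progressions]{An inverse theorem for products of arithmetic progressions over prime fields}
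\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the obstructions to uniformity for the product set of two three-term progressions in $\FF_p$. They are products of a multiplicative character, a phase of the form $x\log x$, and a Heilbronn phase $e(cx^p/p^2)$. The main step classifies the functions that satisfy the fundamental equation of information theory modulo $p$ a positive proportion of the time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
We prove an inverse theorem for the bilinear pattern
\begin{equation}\label{eq:pattern}
(x+id)(y+je),\qquad 0\le i,j\le 2,
\end{equation}
in $\FF_p$, where $p$ is a large prime. The role of the Gowers norm is played by
\[
\|f\|_{\boxtimes}^{16}=\EE_{x,y\in\FF_p,\ h,k\in\FF_p^2}\prod_{\omega,\eta\in\{0,1\}^2}\cC^{|\omega|+|\eta|}f\big((x+\omega\cdot h)(y+\eta\cdot k)\big),
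\]
where $\cC$ is complex conjugation. We write $\tau\colon\FF_p\to\ZZ/p^2\ZZ$ for the Teichm\"uller lift $\tau(x)=x^p \bmod p^2$.

\begin{definition}
A \emph{discrete logarithm} is a map $L\colon\FF_p^\times\to\ZZ\cap\big(-\frac{p-1}2,\frac{p-1}2\big]$ which is a homomorphism modulo $p-1$. A \emph{bracket logarithm} of rank $r$ is a map $\phi\colon\FF_p^\times\to\FF_p$ of the form $\phi=b_1L_1+\dots+b_rL_r$, where the $L_i$ are discrete logarithms and $b_i\in\FF_p$. A \emph{Witt phase} of rank $r$ is a function
\begin{equation}\label{eq:witt}
\theta(x)=\chi(x)\,e\Big(\frac{c\,\tau(x)}{p^2}\Big)\,e\Big(\frac{x\,\phi(x)}{p}\Big),\qquad \theta(0)=0,
\end{equation}
where $\chi$ is a multiplicative character, $c\in\ZZ/p^2\ZZ$, and $\phi$ is a bracket logarithm of rank $r$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are $r\ge0$ and $\eps>0$ such that the following holds for all large primes $p$. If $f\colon\FF_p\to\CC$ has $\|f\|_\infty\le1$ and $\|f\|_\boxtimes\ge\delta$, then
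\[
\big|\EE_{x\in\FF_p}f(x)\overline{\theta(x)}\big|\ge\eps
\]
for some Witt phase $\theta$ of rank $r$. Conversely, for large $p$ any such correlation forces $\|f\|_\boxtimes\gg_{r,\eps}1$.
\end{theorem}

Additive characters are the case $p\mid c$ of the middle factor of \eqref{eq:witt}. The other values of $c$ occur because $\tau$ is multiplicative, and additive modulo $p$, so that
\begin{equation}\label{eq:nine}
\big(\tau(x)+\tau(y)-\tau(x+y)\big)\big(\tau(z)+\tau(w)-\tau(z+w)\big)=0 \quad\text{in }\ZZ/p^2\ZZ.
\end{equation}
The last factor occurs because $x\phi(x)$ obeys the Leibniz rule up to carries. Neither kind of obstruction can be left out (Proposition~\ref{prop:necessary}).

For linear patterns the obstructions are nilsequences. This is the inverse theorem of Green, Tao and Ziegler \cite{gtz} for the norms of Gowers \cite{gowers}. Manners \cite{manners} made it quantitative, and Leng, Sah and Sawhney \cite{lss} obtained quasipolynomial bounds. For recent work on other abelian groups see \cite{cgs,gp,mil}. Polynomial progressions $x+P_i(y)$ are controlled by the same norms \cite{peluse,kuca}.

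Much less is known about patterns that mix sums and products and are not translation invariant. The closest result to ours is due to Green and Sanders \cite{gs}, who showed that the obstructions for $(x,y,x+y,xy)$ are quadratic phases times multiplicative characters. We do not know of an earlier inverse theorem for \eqref{eq:pattern}. The answer has a different nature from theirs. Although the pattern has degree two, it detects the ring $\ZZ/p^2\ZZ$ of Witt vectors of length two, whose addition law has degree $p$.

\subsection{Applications}
Let $f_{ij}\colon\FF_p\to\CC$ be one-bounded. Then
\begin{equation}\label{eq:gvn}
\Big|\EE_{x,d,y,e}\prod_{i,j=0}^2f_{ij}\big((x+id)(y+je)\big)\Big|\le\min_{i,j}\|f_{ij}\|_\boxtimes .
\end{equation}
To see this, change variables so that the chosen term is $(x_1+x_2)(y_1+y_2)$ and every other term omits one of the four variables, and apply the box inequality \eqref{eq:box} below. The same proof works for the products of any two systems of linear forms of Cauchy--Schwarz complexity one, in separate sets of variables. Telescoping gives the following.

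\begin{corollary}
Let $X\subseteq\FF_p$ have density $\alpha$, with $p$ large. Suppose the proportion of $(x,d,y,e)$ for which all nine products \eqref{eq:pattern} lie in $X$ differs from $\alpha^9$ by at least $\delta$. Then $1_X-\alpha$ has correlation $\gg_\delta1$ with a Witt phase of rank $O_\delta(1)$.
\end{corollary}

The same holds for the pattern $\{x,y,x+y\}\cdot\{z,w,z+w\}$. For example, by \eqref{eq:nine} the set of $x$ with $\tau(x)/p^2\in(0.45,0.55)$ modulo $1$ contains no copy of that pattern.

\subsection{Approximate cocycles}
In \cite{manners} the inverse theorem is deduced from a structure theorem for 1\% polynomials. We follow the same division of labour. Our discrete object lies one cohomological degree higher.

A \emph{triangle} is a triple $(z_0,z_1,z_2)$ of distinct field elements, and its \emph{shape} is $u=(z_1-z_0)/(z_2-z_0)$. A function $\ell$ on shapes defines a function
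\begin{equation}\label{eq:lambda}
\lambda(z_0,z_1,z_2)=(z_2-z_0)\,\ell(u)
\end{equation}
on triangles. We also put
\[
W(x,y)=\frac{\tau(x)+\tau(y)-\tau(x+y)}{p}\in\FF_p .
\]
Then $W(tx,ty)=tW(x,y)$, and $-W(u,1-u)$ is the finite logarithm $\li(u)=\sum_{k=1}^{p-1}u^k/k$.

\begin{theorem}\label{thm:1pc}
For every $\delta>0$ there are $r\ge0$ and $\eps>0$ with the following property. Let $U\subseteq\FF_p\setminus\{0,1\}$, let $\ell\colon U\to\FF_p$, and let $A,B,C\colon\FF_p^2\to\FF_p$. Suppose that
\begin{equation}\label{eq:hyp}
\lambda(z_0,z_1,z_2)=A(z_0,z_1)+B(z_1,z_2)+C(z_0,z_2)
\end{equation}
for at least $\delta p^3$ triangles with shape in $U$. Then there are $c,m,m'\in\FF_p$ and a bracket logarithm $\phi$ of rank $r$ such that
\begin{equation}\label{eq:concl}
\ell(u)=c\,W(u,1-u)+u\phi(u)+(1-u)\phi(1-u)+mu+m'
\end{equation}
for at least $\eps p$ values $u\in U$.
\end{theorem}

Kontsevich \cite{kontsevich} observed that $\li$ solves the fundamental equation of information theory
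\begin{equation}\label{eq:feit}
\ell(x)+(1-x)\,\ell\Big(\frac{y}{1-x}\Big)=\ell(y)+(1-y)\,\ell\Big(\frac{x}{1-y}\Big).
\end{equation}
He interpreted this equation as a homogeneous $2$-cocycle identity and deduced a uniqueness theorem for its exact solutions; see also \cite{leinster}. Theorem~\ref{thm:1pc} gives a 1\% version. In it, a second family of solutions appears, given by Shannon's formula.

\begin{corollary}
If $\ell\colon\FF_p\to\FF_p$ satisfies \eqref{eq:feit} for $\delta p^2$ pairs $(x,y)$, then \eqref{eq:concl} holds for $\gg_\delta p$ values of $u$, with $\phi$ of rank $O_\delta(1)$.
\end{corollary}
\begin{proof}
We may assume $p$ is large. Put $x=(z_1-z_0)/(z_2-z_0)$ and $y=(z_2-z_3)/(z_2-z_0)$, and multiply by $z_2-z_0$. The first term becomes $\lambda(z_0,z_1,z_2)$, and the others omit $z_0$, $z_1$ and $z_2$ respectively. Fixing a popular value of $z_3$ gives \eqref{eq:hyp}.
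\end{proof}

\subsection{Limitations and bounds}
The natural goal is an inverse theorem for products of any number of progressions of any length. We fall short of this, and treat only the first case. The identity behind \eqref{eq:nine} shows that $e(x^{p^{d-1}}/p^d)$ is an obstruction for a product of $d$ three-term progressions. This suggests that the general answer consists of nilsequences on $\ZZ/p^m\ZZ\times\FF_p^\times$, evaluated along the Teichm\"uller lift. We have no proof of that statement.

Our proof of Theorem~\ref{thm:1pc} takes place in an ultraproduct. So, in contrast to \cite{manners}, we obtain no explicit bounds for $r$ and $\eps$.

\subsection{Structure of the paper}
Sections~\ref{sec:piecewise}--\ref{sec:algebra} prove Theorem~\ref{thm:1pc}. In Section~\ref{sec:piecewise} we extend \eqref{eq:hyp} to almost all triangles with certain shapes, at the cost of error terms. In Section~\ref{sec:improve} we remove the errors and obtain an exact cocycle. In Section~\ref{sec:algebra} we identify that cocycle. Section~\ref{sec:deduce} deduces the direct part of Theorem~\ref{thm:main}, and Appendix~\ref{app} contains the converse.

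Several devices are borrowed. The plan of gluing sampled translates and then improving the errors to cocycles is from \cite{manners}. Trivializing a real cocycle by averaging is as in \cite{cs,manners}. Working modulo countable ambiguity is in the spirit of \cite{hrushovski}. We also use dependent random choice, and a measurable form of Weil's group chunk argument.

\subsection{Notation and definitions}\label{subsec:notation}
We write $e(x)=\exp(2\pi ix)$ and $e_p(x)=e(x/p)$. The \emph{box inequality} states that if $g_i$ is one-bounded and does not depend on $z_i$, then
\begin{equation}\label{eq:box}
\Big|\EE_{z}G(z)\prod_{i=1}^ng_i(z)\Big|^{2^n}\le\EE_{z^{(0)},z^{(1)}}\prod_{\omega\in\{0,1\}^n}\cC^{|\omega|}G\big(z_1^{(\omega_1)},\dots,z_n^{(\omega_n)}\big).
\end{equation}

In Sections~\ref{sec:piecewise}--\ref{sec:algebra}, $F$ is an ultraproduct of fields $\FF_p$ with $p\to\infty$, so it has characteristic zero. We put $T=F^\times$. Sets and functions that are ultraproducts of finite ones are \emph{internal}. Each power $F^n$ carries its Loeb probability measure $\mu$. We use Fubini's theorem for these measures, and the fact that measurable sets are approximated from inside by internal ones; see \cite{es}. Identities between functions are asserted almost everywhere.

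A function from a measurable subset of $F^n$ to $F$ is \emph{measurable} if, up to a null set, its domain splits into countably many measurable pieces on each of which it agrees with an internal function. It lies in $\cP(z_I)$ if these internal functions can be taken to depend only on the coordinates $z_I$. The pieces may still depend on all coordinates. When $I$ is empty we call the function \emph{locally constant}. Equivalently, it is measurable and takes countably many values off a null set. We write $\psi\equiv\psi'$ if $\psi-\psi'$ is locally constant. The classes $\cP(z_I)$, and sums of them, are closed under addition and under countable patching.

Let $\Gamma$ be the group of maps $g(z)=tz+b$ with $t\in T$ and $b\in F$, acting diagonally on $F^n$. We put
\[
\nabla_g\Psi(R)=\Psi(gR)-t\,\Psi(R),
\]
and write $\nabla_t$ when $b=0$. These operators preserve each $\cP(z_I)$, and $\nabla_g\lambda=0$. We call $\Psi$ \emph{homogeneous} if $\Psi(tR)=t\Psi(R)$ identically.

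Finally, let $H$ be $F$ or $T$, written additively. Its \emph{Kronecker factor} is the $\sigma$-algebra generated by the standard parts of its internal characters. Let $S\subseteq H$ be measurable, and let $q$ be the projection of $1_S$ to this factor. Parseval's identity gives two standard facts.
\begin{enumerate}[label=(K\arabic*)]
\item For each bounded measurable $G\colon H\to\CC$, the convolution $(1_S-q)*G$ vanishes almost everywhere.
\item For each $\eps>0$ there is a finite partition of $H$ into Kronecker measurable sets, such that $\|q(\cdot+s)-q(\cdot+s')\|_1\le\eps$ whenever $s,s'$ lie in the same part.
\end{enumerate}
We write $\cM$ for the Kronecker factor of $T$. By the Gauss sum estimate, the projection of an $\cM$-measurable set to the Kronecker factor of $F$ is constant.

\section{From 1\% cocycles to piecewise structure}\label{sec:piecewise}

\subsection{Outline of the argument}
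Suppose Theorem~\ref{thm:1pc} fails for some $\delta$. Take a counterexample with $r=n$ and $\eps=1/n$ for each $n$. Their primes tend to infinity, since \eqref{eq:concl} can always be arranged at one point. Passing to the ultraproduct, we obtain internal $U,\ell,A,B,C$ such that \eqref{eq:hyp} holds on a set $E$ of triangles of positive measure. It is enough to prove \eqref{eq:concl} on a subset of $U$ of positive measure, with an internal $\phi$ of finite rank.

The function $\lambda$ is equivariant under $\Gamma$, whereas $A,B,C$ and $E$ have no symmetry. Moving \eqref{eq:hyp} around by $\Gamma$ therefore gives many decompositions of $\lambda$, and these can involve unrelated functions on the same edge. We shrink $U$ so that only one function occurs on each edge, up to errors attached to its endpoints. We begin with the tools for handling such errors.

\subsection{Sampling}

\begin{lemma}\label{lem:sample}
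Let $x$ and $y$ be disjoint tuples of variables.
\begin{enumerate}
\item Let $E$ be a measurable set of pairs $(x,y)$. There are $y_1,y_2,\dots$, avoiding any prescribed null set, such that almost every $x$ with $\mu\{y:(x,y)\in E\}>0$ has $(x,y_j)\in E$ for some $j$.
\item If $\psi(x,y)$ is measurable, and locally constant in $y$ for almost every $x$, then $\psi\in\cP(x)$.
\item A function in $\cP(x)\cap\cP(y)$ is locally constant.
\item On any measurable set of triangles, a function that lies both in $\cP(z_0,z_1)$ and in $\cP(z_0,z_2)+\cP(z_1,z_2)$ lies in $\cP(z_0)+\cP(z_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), choose a countable family for which the union of the sections has the largest possible measure. If the relevant uncovered $x$ had positive measure, Fubini's theorem would give a further section that enlarges the union.

For (ii), almost every $(x,y)$ has $\psi(x,y')=\psi(x,y)$ for a positive measure of $y'$. By (i), $\psi(x,y)$ is one of the countably many values $\psi(x,y_j)$.

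For (iii), work on a piece where the function equals both $\psi_1(x)$ and $\psi_2(y)$. By (i), its value is almost always some $\psi_2(y_j)$.

For (iv), work on a piece where the function equals both $\psi(z_0,z_1)$ and $\psi_0(z_0,z_2)+\psi_1(z_1,z_2)$. By (i), we may replace $z_2$ by one of countably many constants.
\end{proof}

To \emph{sample} a variable means to apply (i) and argue on each of the resulting sections. We always choose the samples so that the almost-everywhere statements in use remain true on these sections.

\subsection{Removing noise by dilation}

\begin{lemma}\label{lem:crossed}
Suppose that measurable functions satisfy
\[
\psi_1(ts)=t\,\psi_2(s)+\gamma(t)
\]
on a set $E\subseteq T^2$ of positive measure. Then there are $n,n',k\in F$ such that $\gamma(t)=n'-nt$ and $\psi_2(s)=ks+n$ on a subset of $E$ of positive measure.
\end{lemma}
\begin{proof}
Discard those $t$ whose section in $E$ is null. By Cauchy--Schwarz, a positive measure of $(t,t',s,x)$ have all of $(t,s)$, $(t',s)$, $(t,x/t)$, $(t',x/t')$ in $E$. Put $\rho=t'/t$, $\xi=ts$ and $\sigma=x/t$. The four equations give
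\[
\gamma(t')-\rho\gamma(t)=\psi_1(\rho\xi)-\rho\psi_1(\xi),\qquad
\gamma(t')-\gamma(t)=t\big(\psi_2(\sigma)-\rho\psi_2(\sigma/\rho)\big).
\]
Fix $(\rho,\xi,\sigma)$, with $\rho\ne1$, so that these hold for a positive measure of $t$. Subtracting shows that $\gamma(t)=n'-nt$ for those $t$. On the corresponding part of $E$ we have
\[
\frac{\psi_1(ts)-n'}{ts}=\frac{\psi_2(s)-n}{s}.
\]
This function is locally constant by Lemma~\ref{lem:sample}(iii), applied in the coordinates $(ts,s)$.
\end{proof}

\begin{corollary}\label{cor:affine}
Suppose $s\gamma(t)=P(ts)+Q(s)$ on a set of pairs $(t,s)$ of positive measure, all having $t\in X$. Then $\gamma$ is affine on a subset of $X$ of positive measure.
\end{corollary}
\begin{proof}
Divide by $ts$ and apply Lemma~\ref{lem:crossed} in the variables $1/t$ and $1/s$. It shows that $\gamma(t)/t$ is an affine function of $1/t$ on a subset of $X$ of positive measure.
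\end{proof}

\begin{lemma}\label{lem:denoise}
Let $\Omega\subseteq F^n$ be measurable and invariant under dilations, and let $\Psi\colon\Omega\to F$ be measurable.
\begin{enumerate}
\item If $\nabla_t\Psi\equiv0$ for every $t\in T$, then $\Psi\equiv\Psi_0$ for some homogeneous $\Psi_0$.
\item If $\Psi$ is homogeneous, it vanishes on any set on which it is locally constant.
\item If $\Psi$ is homogeneous and lies in $\cP(z)$ for a single coordinate $z$, then $\Psi=\beta z$ with $\beta$ locally constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Write points of $\Omega$ as $sR$, where $s\in T$ is one of the coordinates and the corresponding coordinate of $R$ is $1$. Part (ii) holds because $s\mapsto s\Psi(R)$ is injective unless $\Psi(R)=0$. For (iii), take $s=z$ and note that $\Psi/z\in\cP(s)\cap\cP(R)$.

We turn to (i). By exhaustion, it suffices to find $\Psi_0$ on some invariant subset of positive measure. By Lemma~\ref{lem:sample}(ii), there is an internal $\gamma$ such that
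\[
\Psi(tsR)=t\Psi(sR)+\gamma(t)
\]
for a positive measure of $(t,s,R)$. Apply Lemma~\ref{lem:crossed} for each fixed $R$ whose section has positive measure. We obtain $n$ such that $(\Psi(sR)-n)/s$ is constant on a positive measure of $s$. Moreover, $-n$ is the slope of a line with which $\gamma$ agrees on a set of positive measure.

There are only countably many such lines, so a single $n$ serves for a positive measure of $R$. By Fubini's theorem there is then a fixed $s_0$ such that
\[
\Psi(sR)=n+\Psi_0(sR),\qquad\text{where }\ \Psi_0(sR):=s\,\frac{\Psi(s_0R)-n}{s_0},
\]
on a set $P$ of positive measure. The hypothesis makes $\Psi-\Psi_0$ locally constant on every dilate of $P$. By sampling, countably many dilates of $P$ cover almost all of the union of the orbits that meet $P$ in positive measure.
\end{proof}

\subsection{Choosing one function on each edge}
Let $\cF(V)$ denote the set of triangles with shape in $V$.

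\begin{proposition}\label{prop:edges}
There are a set $U_1\subseteq U$ of positive measure, new measurable functions $A,B,C$ on $F^2$, and functions $\alpha_i\in\cP(z_i)$ on $\cF(U_1)$, such that
\begin{equation}\label{eq:decomp}
\lambda=A(z_0,z_1)+B(z_1,z_2)+C(z_0,z_2)+\alpha_0+\alpha_1+\alpha_2\quad\text{on }\cF(U_1).
\end{equation}
Moreover, for each $g\in\Gamma$ there are measurable functions $A_0,A_1,B_1,C_0$ on $F^2$ with
\begin{equation}\label{eq:nabla}
\begin{aligned}
\nabla_gA&=A_0+A_1,\\
\nabla_g\alpha_0&\equiv-A_0(z_0,z_1)-C_0(z_0,z_2),\\
\nabla_g\alpha_1&\equiv-A_1(z_0,z_1)-B_1(z_1,z_2).
\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
The group $\Gamma$ acts simply transitively on the triangles of each shape. Discard the shapes for which $E$ contains only a null set of triangles.

Let $\Delta_u$ be the triangle of shape $u$ with $z_0=0$ and $z_1=1$. Call $u,u'$ \emph{linked along the edge $01$} if $g\Delta_u,g\Delta_{u'}\in E$ for a positive measure of $g$. Consider the sets $U_g=\{u:g\Delta_u\in E\}$. The triples $(g,u,u')$ for which $u,u'\in U_g$ are not linked form a null set. Hence some $U_g$ has positive measure and almost all of its pairs are linked. Repeat this inside $U_g$ for the other two edges. We obtain a set $U_1$ in which almost all pairs are linked along each of the three edges.

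For $g(z)=tz+b$, put $A^g(z_0,z_1)=t^{-1}A(gz_0,gz_1)$, and define $B^g,C^g$ likewise. Then $\lambda=A^g+B^g+C^g$ on $g^{-1}E$. Sampling $g$ gives
\[
\lambda=\hat A+\hat B+\hat C\quad\text{on }\cF(U_1),
\]
where $\hat A\in\cP(z_0,z_1)$, $\hat B\in\cP(z_1,z_2)$ and $\hat C\in\cP(z_0,z_2)$. By Lemma~\ref{lem:sample}(iv), for every $g$ we have $\hat A-A^g\in\cP(z_0)+\cP(z_1)$ on $\cF(U_1)\cap g^{-1}E$.

Almost every pair of triangles in $\cF(U_1)$ with the same $(z_0,z_1)$ lies in $g^{-1}E$ for a positive measure of $g$. Sampling $g$ again, we find that
\[
\hat A(z_0,z_1,z_2)-\hat A(z_0,z_1,z_2')\in\cP(z_0)+\cP(z_1).
\]
Now sample $z_2'$, and redefine $A(z_0,z_1)$ as $\hat A(z_0,z_1,z_2')$ for the first sample at which this is defined. Then $\hat A-A\in\cP(z_0)+\cP(z_1)$. Treating $B$ and $C$ in the same way proves \eqref{eq:decomp}.

Apply $\nabla_g$ to \eqref{eq:decomp}. The left side vanishes. Sampling $z_2$ shows that $\nabla_gA=A_0+A_1$ on $F^2$, with $A_i\in\cP(z_i)$. Similarly $\nabla_gB=B_1+B_2$ and $\nabla_gC=C_0+C_2$. Thus
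\[
(\nabla_g\alpha_0+A_0+C_0)+(\nabla_g\alpha_1+A_1+B_1)+(\nabla_g\alpha_2+B_2+C_2)=0.
\]
The three brackets lie in $\cP(z_0)$, $\cP(z_1)$ and $\cP(z_2)$ respectively. Each is locally constant by Lemma~\ref{lem:sample}(iii).
\end{proof}

\section{Improving the piecewise structure}\label{sec:improve}

\subsection{Outline of the argument}
For a function of two variables write
\[
\square A(x,x';y,y')=A(x,y)-A(x,y')-A(x',y)+A(x',y').
\]
If $A_0$ in \eqref{eq:nabla} depended only on $z_0$, and $A_1$ only on $z_1$, then $\square A$ would be equivariant. They do so only piecewise, but the functions $\alpha_0,\alpha_1$ record how to pass between the pieces. We use them to correct $\square A$.

Three times we meet an obstruction which is a locally constant cocycle. Each time we remove it by shrinking a set, using the next lemma.

\subsection{Locally constant cocycles}
Let $H$ be $F$ or $T$, written additively, and let $S\subseteq H$. An \emph{$S$-rectangle} is a tuple $(x_1,x_2;y_1,y_2)$ with $y_j-x_i\in S$ for all $i,j$. A function $\beta$ on $S$-rectangles is a \emph{cocycle} if
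\[
\beta(x_1,x_2;y_1,y_2)+\beta(x_2,x_3;y_1,y_2)=\beta(x_1,x_3;y_1,y_2)
\]
almost everywhere that the terms are defined, and likewise in the $y$ variables.

Almost every pair $(x_1,y_1)$ with $y_1-x_1\in S$ extends to a positive measure of $S$-rectangles. Indeed, by Cauchy--Schwarz, any set of pairs of positive measure contains a positive measure of rectangles.

\begin{lemma}\label{lem:average}
Let $\mu(S)>0$, and let $\beta$ be a locally constant $F$-valued cocycle on $S$-rectangles which is invariant under translation by $H$. Then $\beta$ vanishes on $S'$-rectangles, for some $S'\subseteq S$ of positive measure.

Suppose further that $H=F$, that $S$ is $\cM$-measurable, and that $\beta$ is the restriction of a $\Gamma$-invariant function. Then $S'$ can be taken $\cM$-measurable.
\end{lemma}
\begin{proof}
Let $q$ be the Kronecker projection of $1_S$. Given a bounded invariant function $\Theta$ on $S$-rectangles, and $s=y-x\in S$, put
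\[
I_\Theta(s)=\int\Theta(x,x_*;y,y_*)\,q(y_*-x)\,q(y-x_*)\,dx_*\,dy_*.
\]
The integral is over those $(x_*,y_*)$ which complete an $S$-rectangle. Since $q>0$ almost everywhere on $S$, the same is true of $I_1$.

For an $S$-rectangle $R=(x_1,x_2;y_1,y_2)$, let $N(R)$ be the set of $(x_*,y_*)$ for which all four tuples $R_{ij}=(x_i,x_*;y_j,y_*)$ are $S$-rectangles. The cocycle identities give
\begin{equation}\label{eq:split}
\beta(R)=\sum_{i,j}(-1)^{i+j}\beta(R_{ij})\qquad\text{for }(x_*,y_*)\in N(R).
\end{equation}
We claim that, for almost every $R$ whose four differences $y_j-x_i$ lie in one part of the partition in (K2),
\begin{equation}\label{eq:approx}
\Big|\int_{N(R)}\Theta(R_{ij})-I_\Theta(y_j-x_i)\Big|\le2\eps\|\Theta\|_\infty .
\end{equation}
Take $i=j=1$. The points $x_2,y_2$ enter the integral only through the factor $1_S(y_*-x_2)1_S(y_2-x_*)$. By (K1) this may be replaced by $q(y_*-x_2)q(y_2-x_*)$. By (K2) we may then replace $x_2,y_2$ by $x_1,y_1$, with the stated error.

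We first make $\beta$ take finitely many values. Choose $\eta>0$, a finite set $Z\subseteq F$, and a set $S_1\subseteq S$ of positive measure on which
\[
I_1\ge\eta\qquad\text{and}\qquad I_{1[\beta\notin Z]}\le\eta/20 .
\]
We may assume $S_1$ lies in one part for $\eps=\eta/100$. For almost every $S_1$-rectangle $R$, \eqref{eq:approx} gives $\mu(N(R))\ge0.98\eta$. It also shows that some $\beta(R_{ij})$ lies outside $Z$ on a subset of $N(R)$ of measure at most $0.28\eta$. So $\beta(R)\in Z+Z-Z-Z$ by \eqref{eq:split}.

Now replace $S$ by $S_1$, and redefine $q$, $I_\Theta$ and $N(R)$ accordingly. As $F$ is torsion-free, we may regard $\beta$ as taking values in some $\ZZ^m$, with $\|\beta\|_\infty\le M$ and $M\ge1$. Choose a new $\eta>0$, and a set $S'$ of positive measure on which $I_1\ge\eta$ and $I_\beta$ varies by at most $\eta/10$. We may assume $S'$ lies in one part for $\eps=\eta/(100M)$. Integrating \eqref{eq:split} over $N(R)$ gives
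\[
0.98\,\eta\,|\beta(R)|\le0.2\,\eta+0.08\,\eta
\]
for almost every $S'$-rectangle. Since $\beta(R)$ is an integer vector, it is zero.

Under the further hypotheses $q$ is constant, so no partition is needed. In $I_\Theta(s)$, take $x=0$ and $y=s$, and rescale $x_*,y_*$ by $s$. For $\Gamma$-invariant $\Theta$, the variable $s$ then appears only in three dilates of $1_S$. Approximating $1_S$ by combinations of multiplicative characters shows that $I_\Theta$ is $\cM$-measurable. Hence $S_1$, and then $S'$, can be chosen $\cM$-measurable.
\end{proof}

\subsection{Removing the ambiguity at the vertices}
Let $h_0$ be the result of applying $\square$ to $\alpha_0$ in the variables $z_1,z_2$. It is defined when all four triangles lie in $\cF(U_1)$, and it belongs to $\cP(z_0)$. By \eqref{eq:nabla}, $\nabla_gh_0\equiv0$ for all $g$. Lemma~\ref{lem:denoise}(i) and (iii) therefore give
\[
h_0\equiv\beta z_0,\qquad\text{with $\beta$ locally constant.}
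\]

If a locally constant multiple of $z_0$ is locally constant, then the multiplier is zero. It follows that $\beta$ inherits the cocycle identities from $h_0$. It also follows, from $\nabla_g(\beta z_0)\equiv0$, that $\beta\circ g=\beta$ for every $g$. By Fubini's theorem we may take $\beta$ to be exactly invariant.

In the coordinates $x=z_2-z_0$ and $y=z_1-z_0$, the shape is $y/x$. So $\beta$ is an invariant cocycle on $U_1$-rectangles in the group $T$. By Lemma~\ref{lem:average}, we may shrink $U_1$ so that $h_0\equiv0$.

We treat $\alpha_1$ in the same way, using $(z_0-z_1)/(z_2-z_1)=u/(u-1)$. We arrive at an internal set $U_2\subseteq U_1$ of positive measure such that, on configurations whose triangles lie in $\cF=\cF(U_2)$,
\begin{equation}\label{eq:flat}
\square_{z_1,z_2}\,\alpha_0\equiv0\qquad\text{and}\qquad\square_{z_0,z_2}\,\alpha_1\equiv0 .
\end{equation}

\subsection{An exact cocycle on rectangles}
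From now on, rectangles $(z_0,z_0';z_1,z_1')$ are taken in the additive group $F$.

\begin{proposition}\label{prop:exact}
There are an $\cM$-measurable set $S$ of positive measure, and a homogeneous measurable function $\Lambda$, with the following properties.
\begin{enumerate}
\item On $S$-rectangles, $\Lambda$ is a translation invariant cocycle.
\item On $S$-rectangles, $\Lambda-\square A\in\cP(z_0)+\cP(z_0')+\cP(z_1)+\cP(z_1')$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the triples $(z_0;z_1,z_1')$ such that $(z_0,z_1,z_2)$ and $(z_0,z_1',z_2)$ both lie in $\cF$ for a positive measure of $z_2$. By \eqref{eq:flat} and sampling, there is a function $\nu_0\in\cP(z_0)$ on these triples with
\begin{equation}\label{eq:nu}
\nu_0(z_0;z_1,z_1')\equiv\alpha_0(z_0,z_1,z_2)-\alpha_0(z_0,z_1',z_2),
\end{equation}
as functions of four variables. Likewise there is $\nu_1\in\cP(z_1)$ with
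\[
\nu_1(z_1;z_0,z_0')\equiv\alpha_1(z_0,z_1,z_2)-\alpha_1(z_0',z_1,z_2).
\]
Put
\[
\Psi=\square A+\nu_0(z_0;z_1,z_1')-\nu_0(z_0';z_1,z_1')+\nu_1(z_1;z_0,z_0')-\nu_1(z_1';z_0,z_0').
\]
Its domain is $\Gamma$-invariant. By \eqref{eq:nabla},
\[
\nabla_g\nu_0\equiv A_0(z_0,z_1')-A_0(z_0,z_1),\qquad \nabla_g\nu_1\equiv A_1(z_0',z_1)-A_1(z_0,z_1).
\]
Hence $\nabla_g\Psi\equiv0$ for every $g\in\Gamma$. By Lemma~\ref{lem:denoise}(i), $\Psi\equiv\Lambda$ with $\Lambda$ homogeneous. Property (ii) holds throughout the domain.

Next we choose $S$. Let $q$ be the projection of $1_{U_2}$ to $\cM$. By (K1), for almost all $y,y',y''\in T$,
\[
\int1_{U_2}(y/v)1_{U_2}(y'/v)1_{U_2}(y''/v)\,dv=\int q(y/v)q(y'/v)q(y''/v)\,dv .
\]
If $y,y',y''$ lie in one part from (K2), this is at least $\mu(U_2)^3-2\eps$, which is positive for small $\eps$. Apply the same argument to the set $\{u/(u-1):u\in U_2\}$, and let $S$ be a part of positive measure in the common refinement.

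With this choice, for almost all $z_0$ and $z_1,z_1',z_1''\in z_0+S$, a positive measure of $z_2$ complete all three pairs to triangles of $\cF$. So \eqref{eq:nu} gives
\[
\nu_0(z_0;z_1,z_1')+\nu_0(z_0;z_1',z_1'')\equiv\nu_0(z_0;z_1,z_1''),
\]
and the analogous identity holds for $\nu_1$. Thus $\Lambda$ is defined on almost all $S$-rectangles, and satisfies the cocycle identities up to locally constant errors. These errors are homogeneous, so they vanish by Lemma~\ref{lem:denoise}(ii).

It remains to obtain translation invariance. The function $\Lambda(R+b)-\Lambda(R)$ is locally constant for each $b$, and is homogeneous in $(b,R)$. By Lemmas~\ref{lem:sample}(ii) and~\ref{lem:denoise}(iii), it equals $b\,\beta(b,R)$ with $\beta$ locally constant. We have
\[
(b+b')\,\beta(b+b',R)=b\,\beta(b,R)+b'\,\beta(b',R+b).
\]
The ratio $b/b'$ almost never lies in a given countable set, so the three values of $\beta$ here are equal. Therefore $\beta$ does not depend on $b$ and is translation invariant. It is dilation invariant because $\Lambda$ is homogeneous, and it is a cocycle because $\Lambda$ is. By the second part of Lemma~\ref{lem:average}, we may shrink $S$ to an $\cM$-measurable set of positive measure for which $\beta=0$.
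\end{proof}

\section{Identifying the exact cocycle}\label{sec:algebra}

The set $S$ is additively uniform, so the cocycle $\Lambda$ determines an extension of the whole additive group. The class of that extension is the constant $c$. What remains is the derivative of a function on $S$, and homogeneity forces this function to have the form $y\phi(y)$.

\subsection{The Teichm\"uller term}

\begin{lemma}\label{lem:h2}
Let $\kappa\colon F^2\to F$ be measurable, and suppose that almost everywhere
\[
\kappa(h,k)+\kappa(h+k,l)=\kappa(k,l)+\kappa(h,k+l).
\]
Then there are $c\in F$ and a measurable $\gamma$ with
\[
\kappa(h,k)=c\,W(h,k)+\gamma(h)+\gamma(k)-\gamma(h+k).
\]
\end{lemma}
\begin{proof}
Consider measurable functions on $F$ modulo constants and null sets. Let the distance between two classes be the infimal measure of the set on which representatives differ, and let $\sigma_h$ denote translation by $h$.

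The classes $K_h$ of $y\mapsto\kappa(y,h)$ satisfy $K_{h+k}=K_h+\sigma_hK_k$ for almost all $(h,k)$. For \emph{every} $h$, the class $K_k+\sigma_kK_{h-k}$ is then the same for almost all $k$. This follows by applying the identity to the pairs $(k,k'-k)$ and $(k'-k,h-k')$. Take this class as the definition of $K_h$, which changes only a null set of them. For all $h,h'$, and almost all $k,k'$,
\begin{align*}
K_h+\sigma_hK_{h'}&=K_k+\sigma_kK_{h-k}+\sigma_hK_{k'}+\sigma_{h+k'}K_{h'-k'}\\
&=K_{h+k'}+\sigma_{h+k'}K_{h'-k'}=K_{h+h'} .
\end{align*}

We next approximate all the $K_h$ by an internal family. Let $\eta=10^{-3}$. There is an internal family $K^0_k$ which is within $\eta$ of $K_k$ outside a set of $k$ of measure $\eta$. For each $h$, the function $M_{h,k}=K^0_k+\sigma_kK^0_{h-k}$ is within $2\eta$ of $K_h$ outside a set of $k$ of measure $2\eta$. Choose $k(h)$ internally so that $K'_h=M_{h,k(h)}$ is within $5\eta$ of $M_{h,k}$ for at least two thirds of all $k$. Then $K'_h$ is within $7\eta$ of $K_h$.

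Represent $K_h$ by the function which agrees with $K'_h$ on a set of measure at least $0.99$. With these representatives, $K_h+\sigma_hK_k-K_{h+k}$ is a constant $\kappa'(h,k)$, and $\kappa'$ satisfies the cocycle identity everywhere. It is the majority value of $K'_h+\sigma_hK'_k-K'_{h+k}$, so it is internal. It differs from $\kappa$ by the coboundary of a measurable function, namely the majority value of $K'_h-\kappa(\cdot,h)$.

Finally, $H^2(\ZZ/p\ZZ,\FF_p)$ is one-dimensional. It is spanned by $W$, because $W$ defines the non-split extension $\ZZ/p^2\ZZ$. Applying this to the components of $\kappa'$ proves the lemma.
\end{proof}

Put $w(z_0,z_1)=W(z_0,z_1-z_0)$. We regard a function $a$ on $S$ also as the function $a(z_1-z_0)$ of two variables.

\begin{proposition}\label{prop:witt}
There are $c\in F$ and a measurable $a\colon S\to F$ such that $\Lambda=\square(cw+a)$ on $S$-rectangles.
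\end{proposition}
\begin{proof}
Use the coordinates $y=z_1-z_0$, $y'=z_1'-z_0$ and $h=z_0-z_0'$, so that $y,y',y+h,y'+h\in S$. The cocycle identity in $z_1$, together with sampling, gives $\Lambda=D_h(y)-D_h(y')$ for a measurable function $D$. The cocycle identity in $z_0$ then says that
\[
D_h(y)+D_k(y+h)-D_{h+k}(y)=\kappa(h,k)
\]
does not depend on $y$.

By (K1), for almost all $(h,k,l)$ the set of $y$ with $y,\,y+h,\,y+h+k,\,y+h+k+l\in S$ has measure $\mu(S)^4>0$. So $\kappa$ is defined almost everywhere on $F^2$ and satisfies the hypothesis of Lemma~\ref{lem:h2}. Take $c$ and $\gamma$ from that lemma.

We have $W(y,h)+W(y+h,k)-W(y,h+k)=W(h,k)$. Hence the function $D'_h(y)=D_h(y)-cW(y,h)-\gamma(h)$ obeys
\[
D'_h(y)+D'_k(y+h)=D'_{h+k}(y).
\]
Fixing a typical value of $y+h+k\in S$ gives $D'_h(y)=a(y)-a(y+h)$. To finish, note that
\[
W(y,h)-W(y',h)=\frac{\tau(y)-\tau(y')-\tau(y+h)+\tau(y'+h)}{p}=\square w. \qedhere
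\]
\end{proof}

\subsection{The logarithmic term}

\begin{proposition}\label{prop:log}
There are a bracket logarithm $\phi$ of finite rank, and a set $S'\subseteq S$ of positive measure, such that $a(y)-y\phi(y)$ is affine on $S'$.
\end{proposition}
\begin{proof}
Since $S$ is $\cM$-measurable, there are a finite tuple $L=(L_1,\dots,L_r)$ of discrete logarithms and a real number $0<\varrho<1/4$ with the following property. Every $t$ in the Bohr set
\[
\cB=\{t\in T:\|L(t)\|_\infty\le\varrho(p-1)\}
\]
has $\mu(S\setminus t^{-1}S)\le\mu(S)/10$.

Fix $t\in\cB$, and put $\psi(y)=a(ty)-ta(y)$ on the $\cM$-measurable set $S\cap t^{-1}S$. Both $\Lambda$ and $w$ are homogeneous, so $\square\psi=0$. Thus $\psi(y+h)-\psi(y)$ is a function of $h$ alone. By (K1), this function is defined and additive almost everywhere on $F$. By the linearity test of \cite{blr}, it agrees with a linear map on a set of measure at least $0.9$. Additivity then gives agreement almost everywhere. Hence $\psi$ is affine, and we may write
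\begin{equation}\label{eq:a}
a(ty)=t\,a(y)+t\rho(t)\,y+\sigma(t)\qquad\text{on }S\cap t^{-1}S .
\end{equation}
The functions $\rho$ and $\sigma$ are internal on $\cB$. Indeed, for sufficiently good internal approximations to $a$ and $S$, they are the unique coefficients for which \eqref{eq:a} holds on two thirds of $S$.

Suppose $t,s,ts\in\cB$. Applying \eqref{eq:a} twice gives
\[
\rho(ts)=\rho(t)+\rho(s),\qquad\sigma(ts)=t\sigma(s)+\sigma(t).
\]
Exchanging $s$ and $t$ shows that $\sigma(t)=\sigma_0(t-1)$ on the Bohr set of half the radius, for a constant $\sigma_0$. There \eqref{eq:a} becomes
\begin{equation}\label{eq:a2}
\frac{a(ty)+\sigma_0}{ty}=\frac{a(y)+\sigma_0}{y}+\rho(t).
\end{equation}

We now identify $\rho$, arguing in each finite field separately. It vanishes on the subgroup $\{L=0\}$, whose order is prime to $p$. So it defines a locally additive function on the points of the lattice $\Xi=L(\FF_p^\times)+(p-1)\ZZ^r$ in the cube of radius $\varrho(p-1)$.

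Take a Minkowski-reduced basis $v_1,\dots,v_r$ of $\Xi$. Every $v=\sum m_iv_i$ then has $\sum|m_i|\,\|v_i\|_\infty\ll_r\|v\|_\infty$. For $v$ in a cube smaller by a factor $O_r(1)$, all partial sums stay in the original cube, and so $\rho(v)=\sum m_i\rho(v_i)$. Thus on the smaller cube $\rho$ agrees with a homomorphism $\Xi\to\FF_p$. This extends to $\ZZ^r$, because $(p-1)\ZZ^r\subseteq\Xi$ and $p-1$ is invertible modulo $p$. So on a smaller Bohr set, still of positive measure, $\rho$ equals a bracket logarithm $\phi=\sum b_iL_i$.

Fix $y=y_0$ so that \eqref{eq:a2} holds for a positive measure of $t$ in that Bohr set. Since $\phi(ty_0)-\phi(t)$ takes finitely many values, it is constant on a subset of positive measure. We take $S'$ to be the corresponding set of points $ty_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1pc}}
Write $y_{ij}=z_j-z_i$. Combine Proposition~\ref{prop:exact}(ii) with Proposition~\ref{prop:witt}, and sample $(z_0',z_1')$. This shows that $A-cw-a\in\cP(z_0)+\cP(z_1)$ on the set where $y_{01}\in S$. By Proposition~\ref{prop:log} and \eqref{eq:decomp},
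\begin{equation}\label{eq:last}
\lambda-c\,w(z_0,z_1)-y_{01}\phi(y_{01})\in\cP(z_0,z_2)+\cP(z_1,z_2)
\end{equation}
on the triangles of $\cF$ with $y_{01}\in S'$. These have measure $\mu(U_2)\mu(S')>0$.

Let $\ell_0(u)=cW(u,1-u)+u\phi(u)+(1-u)\phi(1-u)$, and let $\lambda_0$ be associated to it by \eqref{eq:lambda}. Up to locally constant multiples of $y_{01}$ and $y_{12}$, the function $\lambda_0$ equals
\[
c\big(w(z_0,z_1)+w(z_1,z_2)-w(z_0,z_2)\big)+y_{01}\phi(y_{01})+y_{12}\phi(y_{12})-y_{02}\phi(y_{02}).
\]
So \eqref{eq:last} holds for $\lambda_0$ too, and $\lambda-\lambda_0\in\cP(z_0,z_2)+\cP(z_1,z_2)$ on the same set.

Pass to one piece of positive measure and fix a suitable $z_2$. With $s=y_{02}$ and $t=1-u$, so that $y_{12}=ts$, we get
\[
s\,(\ell-\ell_0)(1-t)=P(ts)+Q(s)
\]
on a set of positive measure. By Corollary~\ref{cor:affine}, $\ell-\ell_0$ is affine on a subset of $U_2$ of positive measure. This is \eqref{eq:concl}. \qed

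\section{Deducing the inverse theorem}\label{sec:deduce}

We return to $\FF_p$ with $p$ large. Implied constants may depend on $\delta$. We use Corollary~\ref{cor:affine} in its finite form, with positive proportions in place of positive measures, which follows by taking an ultraproduct of counterexamples.

\subsection{Finding an approximate cocycle}

\begin{lemma}\label{lem:cs}
Let $\lambda\colon\FF_p^n\to\FF_p$. Let $G(z)$ and $g_i(x,z)$ be one-bounded, with $g_i$ independent of $z_i$, and suppose
\[
\Big|\EE_{x\in\FF_p}\EE_{z\in\FF_p^n}G(z)\,e_p(-\lambda(z)x)\prod_{i=1}^ng_i(x,z)\Big|\ge\eta .
\]
Then there are functions $\lambda_i$, with $\lambda_i$ independent of $z_i$, such that $\lambda=\sum_i\lambda_i$ at $\eta^{2^n}p^n$ or more points of the support of $G$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:box} for each $x$, use H\"older's inequality, and average over $x$. We find that a proportion at least $\eta^{2^n}$ of the boxes $(z^{(0)},z^{(1)})$ lie in the support of $G$ and have alternating sum of $\lambda$ equal to zero. Now fix a popular $z^{(1)}$.
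\end{proof}

Suppose $\|f\|_\boxtimes\ge\delta$, and write $f_y(x)=f(yx)$. By definition,
\[
\|f\|_\boxtimes^{16}=\EE_{y_1+y_2=y_3+y_4}\big\|f_{y_1}f_{y_2}\overline{f_{y_3}f_{y_4}}\big\|_{U^2}^4 .
\]
The $U^2$ norm is invariant under dilation. So, with error $O(1/p)$, we may normalize the common sum to be $1$. Fix a popular $y_3$ and put $g=f_{y_3}f_{1-y_3}$. There is then a set $U$ of $\gg p$ shapes, and a function $\ell$ on $U$, such that
\begin{equation}\label{eq:rho}
\rho(u):=\EE_xf(ux)f((1-u)x)\overline{g(x)}\,e_p(-\ell(u)x)
\end{equation}
has $|\rho(u)|\gg1$ for $u\in U$.

For a triangle of shape $u$, rescaling $x$ gives
\[
\rho(u)=\EE_xf(y_{01}x)f(y_{12}x)\overline{g(y_{02}x)}\,e_p\big(-\lambda(z_0,z_1,z_2)x\big).
\]
Apply Lemma~\ref{lem:cs} with $n=3$ and $G=\overline{\rho(u)}1_U(u)$. It gives the hypothesis of Theorem~\ref{thm:1pc}. After shrinking $U$ by a constant factor, we may assume that \eqref{eq:concl} holds on all of $U$.

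\subsection{Removing the Witt phase}\label{subsec:cells}
Write $\car(x,y)=\phi(xy)-\phi(x)-\phi(y)$. This is determined by the \emph{carry pattern} $L(xy)-L(x)-L(y)\in\{0,\pm(p-1)\}^r$. For fixed $x$, the $y$ with a given pattern form a \emph{cell}, by which we mean a set
\[
\{y:L_i(y)\in I_i\text{ for all }i\}
\]
with intervals $I_i$. An intersection of cells is a cell. The sets $\{L_i\le n\}$ form a chain for each $i$. Hence for each $\eta>0$ there is a list of $O_{r,\eta}(1)$ cells such that every cell differs from one of them in at most $\eta p$ points.

Lift $c$ to $\ZZ/p^2\ZZ$ and put $\theta(x)=e(c\tau(x)/p^2)e_p(x\phi(x))$. For $u\in U$ and $x\ne0$,
\[
\theta(ux)\theta((1-u)x)\overline{\theta(x)}
=e_p\Big(x\big[\ell(u)-mu-m'+u\car(u,x)+(1-u)\car(1-u,x)\big]\Big).
\]
Split the average \eqref{eq:rho} according to the carry patterns of $(u,x)$ and $(1-u,x)$. For each $u$, one of the resulting cells contributes $\gg1$. Replace it by a nearby cell from the list. By the pigeonhole principle, the same listed cell $X$ and the same carries $k_1,k_2$ occur for $\gg p$ values of $u$. Therefore
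\begin{equation}\label{eq:three}
\EE_u\big|\EE_xf_1(ux)f_2((1-u)x)f_3(x)\big|\gg1,
\end{equation}
where now
\begin{align*}
f_1(x)&=f(x)\overline{\theta(x)}\,e_p((k_1-m)x),\\
f_2(x)&=f(x)\overline{\theta(x)}\,e_p(k_2x),\\
f_3(x)&=\overline{g(x)}\theta(x)\,e_p(-m'x)1_X(x).
\end{align*}

\subsection{The remaining characters}
Square the inner average in \eqref{eq:three}, and write the second copy of $x$ as $tx$. With $G_{i,t}(y)=f_i(ty)\overline{f_i(y)}$, we get
\[
\EE_t\big|\EE_{y,y'}G_{1,t}(y)G_{2,t}(y')G_{3,t}(y+y')\big|\gg1 .
\]
So there is a set $Y\subseteq\FF_p^\times$ of size $\gg p$, and a function $\gamma$, such that
\[
\rho'(t):=\EE_yf_1(ty)\overline{f_1(y)}\,e_p(-\gamma(t)y)
\]
has $|\rho'(t)|\gg1$ for $t\in Y$.

Replace $y$ by $sy$, and apply Lemma~\ref{lem:cs} with $n=2$ in the variables $(s,ts)$, taking $G=\overline{\rho'(t)}1_Y(t)$. We find that $s\gamma(t)=P(ts)+Q(s)$ for $\gg p^2$ pairs with $t\in Y$. By Corollary~\ref{cor:affine}, $\gamma(t)=\xi t-\xi'$ for $\gg p$ values $t\in Y$.

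For these $t$, $\rho'(t)$ is the multiplicative correlation of $f_1(y)e_p(-\xi y)$ with $f_1(y)e_p(-\xi'y)$. By Parseval's identity on $\FF_p^\times$, the first of these functions has correlation $\gg1$ with a multiplicative character $\chi$. So $f$ correlates with $\chi\theta$ times an additive character. The additive character is absorbed by changing $c$ by a multiple of $p$. This proves the direct part of Theorem~\ref{thm:main}. \qed

\appendix
\section{Witt phases as obstructions}\label{app}

\begin{proof}[Proof of the converse part of Theorem~\ref{thm:main}]
For $G\colon\FF_p^2\to\CC$, let $\|G\|$ be the box norm of $G(x_1+x_2,y_1+y_2)$ in its four variables. Then $\|f\|_\boxtimes$ is the norm of $f(xy)$. By \eqref{eq:box}, $|\EE\,G(x,y)g(x)g'(y)|\le\|G\|$ for one-bounded $g,g'$.

The norm is unchanged if $G$ is multiplied by $e_p(xP(y))$ or $e_p(yP(x))$, for any function $P$. It is also unchanged under multiplication by $e(c\tau(x)\tau(y)/p^2)$, since second derivatives of $\tau$ are multiples of $p$.

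Suppose $f$ has correlation $\eps$ with \eqref{eq:witt}. Then $|\EE_{x,y}f(xy)\overline{\theta(xy)}|\ge\eps/2$. For $xy\neq0$,
\[
\theta(xy)=\chi(x)\chi(y)\,e\big(c\tau(x)\tau(y)/p^2\big)\,e_p\big(xy\phi(x)+xy\phi(y)+xy\car(x,y)\big).
\]
Restrict to one carry pattern which contributes $\gg_{r,\eps}1$. By the list of cells from Section~\ref{subsec:cells}, the indicator of that pattern is close in $L^1$ to a sum of $O_{r,\eps}(1)$ indicators of product sets. One of these contributes $\gg_{r,\eps}1$. The facts above now give $\|f\|_\boxtimes\gg_{r,\eps}1$.
\end{proof}

The next result shows that $e(\tau(x)/p^2)$ is asymptotically orthogonal to all Witt phases of bounded rank with $p\mid c$. It also shows that, for an injective discrete logarithm $L$, the phase $e_p(xL(x))$ is asymptotically orthogonal to all Witt phases of rank zero. For $\chi=1$ and $\phi=0$ it is a qualitative form of Heath-Brown's estimate for Heilbronn's sum \cite{hb}. The proof is a sum-product argument of the kind used in \cite{bourgain}.

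\begin{proposition}\label{prop:necessary}
Let $\theta$ be a Witt phase of rank $r$ with $|\EE\,\theta|\ge\eps$, and let $p$ be large in terms of $r$ and $\eps$. Then $p\mid c$, and $\phi$ is constant on a set of size $\gg_{r,\eps}p$.
\end{proposition}
\begin{proof}
Implied constants depend on $r$ and $\eps$. We have $\|\theta\|_{U^2}\ge\eps$. So for $\gg p^3$ quadruples of nonzero elements with $y_1+y_2=y_3+y_4$, the average over $t$ of $\theta(ty_1)\theta(ty_2)\overline{\theta(ty_3)\theta(ty_4)}$ has size $\gg1$. Up to a constant factor, this product is
\[
e_p\Big(t\Big[\frac cp\sum_i\pm\tau(y_i)+\sum_i\pm y_i\big(\phi(y_i)+\car(y_i,t)\big)\Big]\Big).
\]
By the Gauss sum estimate, the nontrivial additive Fourier coefficients of a cell are $O(p^{-1/2}\log^rp)$. So the square bracket vanishes for some values $k_i$ of the carries. We may take the same $k_i$ for $\gg p^3$ quadruples.

If $p\nmid c$, let $\mathcal R=\ZZ/p^2\ZZ$ and $G_i(y)=c\tau(y)+py(\phi(y)+k_i)$. If $p\mid c$, let $\mathcal R=\FF_p[\pi]/(\pi^2)$ and $G_i(y)=y+\pi y(\phi(y)+k_i)$. In both cases $\sum\pm G_i(y_i)=0$ for these quadruples. By H\"older's inequality, one of the sets $X=G_i(\FF_p^\times)$ has additive energy $\gg p^3$.

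Let $J$ be the maximal ideal of $\mathcal R$. The set $X$ consists of units and injects into $\mathcal R/J=\FF_p$. The ratio set $X/X$ has at most $3^r$ elements in each class modulo $J$. By the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite{tv}, there is $X'\subseteq X$ with $|X'|\gg p$ and $|n(X'-X')|\ll_np$ for each $n$.

There are $\gg p$ elements $g\in X/X$ for which $Y_g=X'\cap gX'$ has size $\gg p$. By the Cauchy--Davenport theorem, there is $n=O(1)$ such that every $P_g=n(Y_g-Y_g)$ surjects onto $\FF_p$. Let $V=3n(X'-X')\cap J$. Then $|V||X'|=|V+X'|\ll p$, so $|V|=O(1)$.

If $3P_g$ contains a nonzero $v\in J$, then $v$ and $g^{-1}v$ both lie in $V$. These two elements determine $g$ modulo $J$, so this happens for only $O(1)$ values of $g$. For any other $g$, the set $P_g$ is an additive subgroup mapping isomorphically onto $\mathcal R/J$.

No such subgroup exists in $\ZZ/p^2\ZZ$, so $p\mid c$. Since $Y_g$ lies in a coset of $P_g$, we have $\phi(y)=b+b'/y$ on a set $Y$ of size $\gg p$. If $b'\ne0$, then for $y,y'\in Y$ the ratio $y/y'\neq1$ determines $1/y-1/y'$ up to $3^r$ choices. This would give $|Y|^2\ll p$. Hence $b'=0$.
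\end{proof}

\end{document}
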